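# Which right-angled Artin groups contain surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the finite graphs Γ whose right-angled Artin group A(Γ) contains a closed hyperbolic surface group, and we show that the condition can be tested in polynomial time. Crisp, Sageev and Sapir had settled graphs with at most eight vertices. We also prove that if A(Γ) contains no such surface group, then all its finitely generated subgroups without ℤ² are free. Kim's conjecture on amalgams over cliques follows from the same theorem. Finally, the number of minimal graphs that give surface subgroups grows at least exponentially with the number of vertices.

## 1. Introduction

Let Γ be a finite simple graph with vertex set V. The group A(Γ) is generated by V, subject to the relations that adjacent vertices commute. A *surface group* is the fundamental group of a closed orientable surface of genus at least two. A *hole* is an induced cycle of length at least five, and an *antihole* is a hole of the complement graph.

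Crisp, Sageev and Sapir [CSS, Problem 1.1] asked which groups A(Γ) contain a surface group. Sapir [Sa, §7] asked whether this is decidable. The best previous results are the following.

- A(Γ) contains a surface group if Γ has a hole (Servatius, Droms and Servatius [SDS]) or an antihole (Kim [K1]).
- Crisp, Sageev and Sapir found eight minimal examples other than holes. With computer assistance they showed that these and the holes account for all examples with at most eight vertices [CSS, Theorem 1.2]. Kim [K2] derived further examples by co-contraction.
- There is no surface subgroup if Γ is chordal or chordal bipartite, or if certain reduction moves reduce it completely [CSS, K2].

Koberda [Ko] remarked in July 2026 that no complete characterization seemed to be known. We give one.

### Notation

We identify a set S ⊆ V with its induced subgraph, and write A(S) for the subgroup it generates. Let N(S) be the set of vertices outside S with a neighbour in S, and put N[S] = S ∪ N(S). Let C(S) be the set of vertices adjacent to every vertex of S. Its elements and subsets are called *complete to* S.

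A nonempty set is *co-connected* if it is connected in the complement graph. The *co-components* of S are its maximal co-connected subsets. The group A(S) is the direct product of the groups of its co-components.

**Definition.** A *chain* of length m ≥ 1 is a sequence of triples $(L_j,T_j,R_j)$, $0\le j\le m$, each consisting of three disjoint subsets of V, with the following properties.

- **(C1)** No edge joins $L_j$ to $R_j$. Moreover $L_0\subseteq\dots\subseteq L_m$ and $R_0\supseteq\dots\supseteq R_m$.
- **(C2)** For $1\le j\le m$, the set $T_{j-1}\cup T_j$ has co-components $X_j\subseteq T_{j-1}$ and $Y_j\subseteq T_j$. There are nonadjacent vertices $x_j\in X_j\cap L_j$ and $x'_j\in X_j\cap T_j$. There are also nonadjacent vertices $y_j\in Y_j\cap R_{j-1}$ and $y'_j\in Y_j\cap T_{j-1}$.
- **(C3)** Some $l\in L_0$ is complete to $T_0$, and some $r\in R_m$ is complete to $T_m$.

We write $S_j=V\setminus(L_j\cup R_j)$. Note that $X_j\ne Y_j$, because $x_j\notin T_j$. The definition is symmetric under *reversal*, which reverses the sequence and exchanges L with R.

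### Results

**Theorem A.** *For every finite graph Γ the following are equivalent.*

- *(a) A(Γ) contains a surface group.*
- *(b) A(Γ) has a finitely generated non-free subgroup that contains no ℤ².*
- *(c) The fundamental group of some compact orientable surface of negative Euler characteristic, possibly with boundary, embeds in A(Γ) so that each boundary element is conjugate into a subgroup generated by a clique.*
- *(d) Γ has a hole, an antihole or a chain.*

**Theorem B.** *These conditions can be decided in time polynomial in |V|.*

Let 𝒩 be the class of graphs for which the conditions fail.

**Corollary C.**

1. *If Γ ∈ 𝒩, every word-hyperbolic subgroup of A(Γ) is free.*
2. *An amalgam of two graphs in 𝒩 over a clique lies in 𝒩.*
3. *If distinct vertices a and b have the same neighbours outside {a,b}, then Γ ∈ 𝒩 if and only if Γ − b ∈ 𝒩.*

These statements answer Problems 1.9, 1.6 and 1.7 of [CSS], respectively. Statement 2 is also Conjecture 1.1 of [K2].

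The last result shows that no finite extension of the list in [CSS] could replace condition (d).

**Theorem D.** *For each n ≥ 7 there are at least $2^{n-7}$ nonisomorphic graphs on n vertices that have no hole or antihole, do not lie in 𝒩, and have all their proper induced subgraphs in 𝒩.*

Two ideas come from [CSS] and [K2]: cutting along separators of Γ, and using the scarcity of commuting elements. Lemma 2.2 builds on a lemma of Hayward [H], and is related to the Chudnovsky–Seymour argument presented in [CSS]. We use standard Bass–Serre theory [Se, SW] throughout.

## 2. Two lemmas on graphs

A *fan* is an induced path $p_0,\dots,p_{k+1}$ with k ≥ 2, together with a set W, such that $p_0$ and $p_{k+1}$ are the only vertices of the path complete to W. The set W is then nonempty and disjoint from the path. A hole gives a fan with |W| = 1. We also note the following.

**(∗)** Let $a_1,\dots,a_6$ be distinct vertices. Suppose that consecutive ones are nonadjacent and that all other pairs, except possibly $a_1a_6$, are adjacent. Then the path $a_3,a_5,a_2,a_4$ and the set $\{a_1,a_6\}$ form a fan.

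Hence a graph without fans has no hole or antihole.

**Lemma 2.1.** *A graph with a fan has a hole, an antihole or a chain. If the set W of the fan is co-connected, the graph has a hole or an antihole.*

*Proof.* Fix a fan and an index 1 ≤ i < k. Suppose the complement graph has a path from $p_i$ to $p_{i+1}$ with interior W′ ⊆ W. Then W′ is co-connected. It forms a fan with the subpath between the nearest W′-complete vertices on either side of $p_ip_{i+1}$.

For the second statement, choose a fan with W co-connected and |W| minimal. By the preceding remark, for each i a shortest complement path from $p_i$ to $p_{i+1}$ through W uses all of W. So W is an induced path $w_1,\dots,w_s$ of the complement. If s = 1 we have a hole.

If s ≥ 2, each of $p_1,p_2,\dots,p_k$ has exactly one non-neighbour in W. We may assume that these are alternately $w_1$ and $w_s$. The following cyclic sequence is then an antihole:

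$$p_1,w_1,\dots,w_s,p_2,p_0,p_3\quad(k=2),\qquad p_3,w_1,\dots,w_s,p_2,p_0\quad(k\ge3).$$

Now take any fan in a graph without holes or antiholes. By what we have proved, $p_j$ and $p_{j+1}$ lie in different co-components of $W\cup\{p_j,p_{j+1}\}$ for 1 ≤ j < k. Each has a non-neighbour in W. So the triples

$$\big(\{p_0,\dots,p_j\},\ W\cup\{p_{j+1}\},\ \{p_{j+2},\dots,p_{k+1}\}\big),\qquad 0\le j\le k-1,$$

form a chain, with $x_j=p_j$ and $y_j=p_{j+1}$. ∎

**Lemma 2.2.** *Suppose Γ has no fan. Let X be co-connected, let W ⊆ C(X), and let F be a connected set with X ⊆ N(F). Then some vertex of F is complete to X or complete to W.*

*Proof.* We may assume that F ∩ W = ∅ and that no vertex of F is complete to W. Form Γ′ from the induced graph on F ∪ X by adding a new vertex z whose neighbourhood is X.

We claim that Γ′ has no hole or antihole. Any such subgraph contains z. Deleting z from a hole leaves a path with ends in X and interior in F, which forms a fan with W. Deleting z from an antihole of length at least six leaves an induced complement path $f,u_1,\dots,u_s,f'$, where $f,f'\in F$, $u_i\in X$ and s ≥ 3. Choose w ∈ W nonadjacent to f. The first six terms of $w,f,u_1,\dots,u_s,f'$ satisfy (∗). Both cases give a fan in Γ, which proves the claim.

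It now follows, as in [H], that each co-connected X′ ⊆ X has a complete vertex in F. We include the argument, by induction on |X′|. The case |X′| = 1 is clear. Otherwise choose u ∈ X′ with X′ − u co-connected. Take a shortest path $u,q_1,\dots,q_t$ with all $q_i\in F$ and with $q_t$ complete to X′ − u. If t ≥ 2, then $z,u,q_1,\dots,q_t$ and X′ − u form a fan in Γ′, contrary to the second statement of Lemma 2.1. So $q_1$ is complete to X′. ∎

## 3. A chain gives a surface group

We use four-holed spheres for each step of a chain. Probability serves only to arrange that their boundary circles can be matched. Every random object below takes finitely many values, with rational probabilities.

**Lemma 3.1.** *There are random elements $\omega_S\in A(S)$, for S ⊆ V, with the following properties.*

1. *Every vertex of S has odd exponent sum in every value of $\omega_S$.*
2. *$\omega_S^{-1}$ has the same distribution as $\omega_S$.*
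3. *If S is complete to S′, then $\omega_{S\cup S'}$ is distributed as a product of independent copies of $\omega_S$ and $\omega_{S'}$.*
4. *If S is co-connected and P ⊊ S, there is a random pair $(\xi,w)\in A(S)\times A(P)$ such that w is distributed as $\omega_P$. Up to conjugacy in A(S), each of $\xi w$ and $\xi^{-1}w$ is distributed as $\omega_S$.*

*Proof.* Put $\omega_\emptyset=1$ and proceed by induction on |S|. If S has several co-components, multiply independent copies of their elements. If S is co-connected, put

$$\omega_S=\Big(\kappa_S\prod_{P\subsetneq S}\omega_P\Big)^{\varepsilon}.$$

The factors are independent copies in a fixed order, and ε is an independent uniform sign. The fixed element $\kappa_S\in A(S)$ corrects the parities so that (1) holds. Properties (2) and (3) are clear.

For (4), cyclically permute the bracket into the form $\xi_0\omega_P$. Put $\xi=\xi_0^\varepsilon$ and $w=\omega_P^\varepsilon$. Then ξw is conjugate to $\omega_S$. By (2), w is distributed as $\omega_P$ and is independent of $(\xi_0,\varepsilon)$. Hence $(\xi^{-1},w)$ and $(\xi,w)$ have the same distribution. ∎

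Let Sal(S) denote the Salvetti complex of A(S). Let Σ be a four-holed sphere, with its boundary circles divided into two pairs $\partial_-\Sigma$ and $\partial_+\Sigma$. An arc with ends on the boundary, not necessarily embedded, is *essential* if it is not homotopic into the boundary relative to its ends.

**Lemma 3.2.** *Given a chain and 1 ≤ j ≤ m, there is a random map $f:\Sigma\to\mathrm{Sal}(T_{j-1}\cup T_j)$ with the following properties.*

1. *Each circle of $\partial_+\Sigma$ maps into $\mathrm{Sal}(T_j)$, and its conjugacy class there is distributed as that of $\omega_{T_j}^2$. The same holds for $\partial_-\Sigma$ and $T_{j-1}$.*
2. *Every value of f is π₁-injective. No essential arc with both ends on $\partial_+\Sigma$ has image homotopic into $\mathrm{Sal}(S_j)$ relative to its ends. The same holds for $\partial_-\Sigma$ and $S_{j-1}$.*

*Proof.* Write $X=X_j$, $Y=Y_j$ and $O=(T_{j-1}\cup T_j)\setminus(X\cup Y)$. The target is Sal(X) × Sal(Y) × Sal(O). We define the three coordinates of f independently.

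Let Θ be the graph with vertices 1, 2, 3, 4, with edges 1→2, 2→1, 3→4, 4→3 labelled w, and with edges 1→3, 4→2 labelled ξ. It embeds in the sphere with four faces, which read

$$w^2,\quad w^2,\quad(\xi w)^2,\quad(\xi^{-1}w)^2.$$

Identify Σ with a regular neighbourhood of Θ, so that $\partial_+\Sigma$ corresponds to the first two faces. Take (ξ,w) from Lemma 3.1(4) for $X\cap T_j\subsetneq X$. The labels then define $f_X:\Sigma\to\Theta\to\mathrm{Sal}(X)$.

Define $f_Y$ in the same way from $Y\cap T_{j-1}\subsetneq Y$, exchanging the roles of $\partial_-\Sigma$ and $\partial_+\Sigma$.

To define $f_O$, collapse a simple closed curve separating $\partial_-\Sigma$ from $\partial_+\Sigma$. This gives a wedge of two annuli. Project each annulus to its core, and map the cores to loops representing $\omega^2_{O\cap T_{j-1}}$ and $\omega^2_{O\cap T_j}$.

Property (1) follows from Lemma 3.1(2)–(4).

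For (2), compose f with the retraction onto $\mathrm{Sal}(\{x_j,x'_j\})$, whose fundamental group is free of rank two. The composite depends only on $f_X$. Since $x_j\in L_j$, the retraction sends $A(S_j)$ into $\langle x'_j\rangle$. The image $\bar w$ of w is an odd power of $x'_j$. The image $\bar\xi$ of ξ has odd exponent sum in $x_j$. So $\bar\xi$ and $\bar w$ do not commute, and they freely generate a free group.

Every reduced path in Θ reads a reduced word in ξ and w. This proves injectivity. An essential arc with ends on $\partial_+\Sigma$ corresponds, after sliding its ends, to a reduced path that uses a ξ-edge. Its image does not commute with $\bar w$, so it is not in $\langle x'_j\rangle$. The argument for $\partial_-\Sigma$ is the same, with $y_j$ and $y'_j$. ∎

**Proposition 3.3.** *If Γ has a chain, then A(Γ) contains a surface group.*

*Proof.* Put $B_0=V\setminus R_0$, $B_{m+1}=V\setminus L_m$, and $B_j=V\setminus(L_{j-1}\cup R_j)$ for 1 ≤ j ≤ m. By (C1),

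$$A(\Gamma)=A(B_0)*_{A(S_0)}A(B_1)*_{A(S_1)}\cdots*_{A(S_m)}A(B_{m+1}).$$

Form the corresponding graph of spaces from Salvetti complexes.

Let q be a common denominator of all the probabilities in Lemma 3.2. At each level 1 ≤ j ≤ m, take q copies of Σ and map them to $\mathrm{Sal}(B_j)$, realizing the distribution of f exactly.

For 1 ≤ j < m, each conjugacy class of $A(T_j)$ occurs equally often among the positive circles of level j and the negative circles of level j+1. Match these circles. Join each matched pair by a tube, mapped across $\mathrm{Sal}(S_j)\times[0,1]$ by a free homotopy.

Each class occurs an even number of times among the negative circles of level 1, because the two circles of $\partial_-\Sigma$ have the same distribution. Pair circles of equal class. Join each pair by tubes to the two ends of an annulus in

$$\mathrm{Sal}(T_0)\times\mathrm{Sal}(\{l\})\subseteq\mathrm{Sal}(B_0),$$

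namely the product of a loop in that class with the l-loop. This annulus is π₁-injective. Its essential arcs have l-exponent ±1, so they cannot be homotoped into $\mathrm{Sal}(S_0)$. Treat the positive circles of level m in the same way, using r.

We obtain a closed surface, each component of which has negative Euler characteristic. Consider a nontrivial loop in it. If the loop is freely homotopic into one of the four-holed spheres or annuli, its image is nontrivial. Otherwise it is freely homotopic to a cyclic concatenation of essential arcs in these pieces and arcs crossing tubes. Its image is then a reduced loop in the graph of groups, by Lemma 3.2(2) and the preceding paragraph. It is nontrivial by the normal form theorem.

So each component is π₁-injective. Pass to its orientable double cover if necessary. ∎

## 4. A subgroup gives a chain

A *clique element* of A(Γ) is an element conjugate into a subgroup generated by a clique. Call H ≤ A(Γ) *irreducible* if it is noncyclic, contains no ℤ², and has the following property. Whenever H acts on a tree without inversions, with trivial edge stabilizers and with all its clique elements elliptic, it fixes a vertex.

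Call a chain *normal* if it satisfies two further conditions, which we record for the algorithm.

- **(N1)** For each j, one of $L_j$, $R_j$ is a connected set $D_j$ with $N(D_j)=S_j$.
- **(N2)** $X_j$ and $Y_j$ are co-components of $S_{j-1}\cup S_j$.

**Proposition 4.1.** *If A(Γ) has an irreducible subgroup, then Γ has a fan or a normal chain.*

Throughout this section we assume that Γ has neither, and that H is irreducible. The letters K, K′, … denote conjugates of H. We first show by induction that certain connected sets contain half of a chain. We then find two halves that fit together, which is a contradiction.

### 4.1 Active sets

A set J ⊆ V is *K-active* if K ∩ A(J) ≠ 1. A *leader* of an active set J is a co-component Z such that J ∖ Z is not active. Equivalently, K ∩ A(J) projects injectively to A(Z). Let $\lambda_K(J)$ be the union of the leaders. A *J-conjugate* of K is a conjugate by an element of A(J).

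**Lemma 4.2.** *Let J be K-active and put $\lambda=\lambda_K(J)$.*

1. *The set λ is active. Every active subset of J meets every leader of J.*
2. *Let Z be a co-component of J, and let J ∖ Z ⊆ W ⊆ C(Z). Then W is active either for all J-conjugates of K or for none. In particular, J has the same leaders for all J-conjugates.*
3. *If λ ⊆ J′ ⊆ λ ∪ C(λ), then J′ has the same leaders as J.*
4. *Let J ⊆ J′. A leader of J′ contained in J is a leader of J. If some vertex of J′ ∖ J is not complete to λ, then some leader of J′ is not contained in J.*

*Proof.* (1) The group K ∩ A(J) is torsion-free and contains no ℤ². Any two of its nontrivial normal subgroups therefore intersect nontrivially, since otherwise they would commute. So the normal subgroups K ∩ A(J ∖ Z), with Z ranging over the non-leaders, have nontrivial intersection. This intersection lies in A(λ). The second assertion follows from the definition.

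(2) The group A(J) normalizes A(W).

(3) The set λ is an active union of co-components of J′, so $\lambda_K(J')\subseteq\lambda$. Then $\lambda_K(J')$ is an active subset of J, so it meets every leader of J.

(4) The first assertion follows from the definition. If $\lambda_K(J')\subseteq J$, then $\lambda_K(J')$ is an active union of co-components of J, so it contains λ. It is also complete to J′ ∖ J. ∎

A vertex d is *K-visible* if some element of K has a shortest word beginning with $d^{\pm1}$. We use two standard facts about shortest words in A(Γ). A shortest word for an element of A(S) uses only letters from S. If a letter is appended to a shortest word, the result is either shortest or becomes shortest on deleting that letter and one occurrence of its inverse.

For E ⊆ V, let $\mathcal T_E$ be the Bass–Serre tree of

$$A(\Gamma)=A(V\setminus E)*_{A(N(E))}A(N[E]).$$

Every clique lies in V ∖ E or in N[E], so clique elements are elliptic on $\mathcal T_E$.

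**Lemma 4.3.**

1. *If K ∩ A(W) is not contained in A(J), then some vertex of W ∖ J is visible for some J-conjugate of K.*
2. *If E contains a K-visible vertex and V ∖ E is K-active, then N(E) is K-active.*

*Proof.* (1) Take h ∈ K ∩ A(W) outside A(J). Write a shortest word for h as $s\,d^{\pm1}u$, where d is its first letter outside J. Then $s^{-1}hs=d^{\pm1}us$. Shortening this word deletes only letters from J.

(2) Let e be the edge of $\mathcal T_E$ with stabilizer A(N(E)), and let v be its endpoint with stabilizer A(V ∖ E). Take h ∈ K with a shortest word beginning in E. Read this word from the left and cut it into maximal blocks, alternately over N[E] and over V ∖ E. Each block begins with a letter outside N(E), so no block lies in A(N(E)). Hence the geodesic from v to hv begins with e.

Suppose that e has trivial stabilizer in K, and collapse all edges outside Ke. The resulting K-tree has trivial edge stabilizers. The images of v and hv are distinct and both have nontrivial stabilizers, so K fixes no vertex. This contradicts irreducibility. ∎

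### 4.2 Pockets

A connected set D is *tight* if the following holds. Whenever X ⊆ N(D) is co-connected, G ⊆ D is connected and X ⊆ N(G), some vertex of G is complete to X.

A *pocket* is a pair (D,K) such that D is connected and tight, D contains a K-visible vertex, and N(D) is K-active.

A *half-chain* for this pocket is a sequence of triples $(V\setminus N[D_j],T_j,D_j)$, $0\le j\le k$, with k ≥ 0, such that:

- each $D_j$ is connected and $T_j\subseteq N(D_j)$;
- $D_0=D$ and $T_0=\lambda_K(N(D))$;
- (C1), (C2) and (N2) hold;
- some vertex of $D_k$ is complete to $T_k$.

A pocket is *good* if it has a half-chain. We shall prove that every pocket is good.

**Lemma 4.4.** *Let (D,K) be good. If a vertex outside N[D] is complete to $\lambda_K(N(D))$, then so is some vertex of D.*

*Proof.* A half-chain with k ≥ 1 would be a normal chain. So k = 0. ∎

**Lemma 4.5.** *Let (F,K) be a pocket and put J = N(F). Suppose that no vertex of F is complete to $\lambda_K(J)$, and that every pocket (E,K) with E ⊊ F is good. Then there is a set J′ with J ⊊ J′ ⊆ N[F] and the following properties.*

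1. *All components of F ∖ J′ are tight.*
2. *Some leader of J′ is not contained in J.*
3. *For each such leader Z, either C(Z) ∩ N[F] is K-active, or there is a component E of F ∖ J′ such that (E,K) is a pocket, Z ⊆ N(E) and $\lambda_K(J')\not\subseteq N(E)$.*

*Proof.* By Lemma 4.2(4), property (2) holds for every J′ with J ⊊ J′ ⊆ N[F].

Let d ∈ F be visible. It is not complete to J. Let E be a maximal connected subset of F that contains d and satisfies $J\not\subseteq N(E)$. Put

$$M=J\setminus N(E),\qquad I=N(E)\cap F,\qquad J_1=J\cup I.$$

Both M and I are nonempty, and E is a component of $F\setminus J_1$.

Let X be a co-component of J that meets M, and let u ∈ I. By maximality, X ⊆ N(E ∪ {u}). Since F is tight, E ∪ {u} contains a vertex complete to X. No vertex of E is complete to X, so u is. Therefore X is also a co-component of $J_1$. Since $J_1\setminus M=N(E)$, we conclude:

**(†)** Every co-component of $J_1$ that meets I is contained in N(E) and is complete to M.

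We next show that the components of $F\setminus J_1$ are tight. Co-connected subsets of J are covered by the tightness of F. So let $X\subseteq J_1$ be co-connected and meet I. Apply Lemma 2.2 with W = M. It shows that each connected G ⊆ E with X ⊆ N(G) has a vertex complete to X. In particular, E contains such a vertex e. For G in any other component, apply Lemma 2.2 with W = {e}.

By Lemma 4.3(2), (E,K) is a pocket. Put $B=\lambda_K(J_1)$. If $B\not\subseteq N(E)$, then $J'=J_1$ has the required properties, by (†).

Suppose instead that B ⊆ N(E). Then $B=\lambda_K(N(E))$ by Lemma 4.2(3), and M is complete to B. By Lemma 4.4, E meets C(B). Put

$$J'=J\cup(F\cap C(B)).$$

Since J ∖ B ⊆ C(B), every co-connected subset of J′ lies in J or in C(B). No vertex of F ∖ J′ is complete to B. So (1) follows from the tightness of F and from Lemma 2.2 with W = B. Finally, a leader Z of J′ that is not contained in J lies in C(B). Hence C(Z) ∩ N[F] contains the active set B, which gives (3). ∎

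### 4.3 The maximality argument

Fix D and K such that either (D,K) is a pocket or D = V. Consider sets J with N(D) ⊆ J ⊆ N[D].

The *arms* of J are the components of D ∖ J. A *side* of J is a pocket (E,K′) in which E is an arm and K′ is a J-conjugate of K. If D ≠ V, we also count (D,K) as a side. Every side (E,K′) satisfies N(E) ⊆ J.

Call J *admissible* if it is K-active, it meets D, its arms are tight, and each leader Z of J satisfies at least one of the following.

- **(α)** C(Z) ∩ N[D] is K-active.
- **(β)** Some side (E,K′) has Z ⊆ N(E) and $\lambda_K(J)\not\subseteq N(E)$.

**Lemma 4.6.** *Suppose that every pocket (E,K′) with E ⊊ D is good, and that an admissible set exists. Then D ≠ V, and (D,K) is good.*

*Proof.* Take a maximal admissible set J and put $\lambda=\lambda_K(J)$. Its arms are proper subsets of D.

*Step 1: every leader satisfies (β).*

Suppose that a leader Z does not. Then W = C(Z) ∩ N[D] is active, while W ∩ J = J ∖ Z is not. By Lemma 4.3(1), some d ∈ W ∖ J is visible for a J-conjugate K′ of K. Let F be the arm containing d. By Lemma 4.3(2), (F,K′) is a pocket, and Z ⊆ N(F). Since (β) fails, λ ⊆ N(F). Thus $\lambda_{K'}(N(F))=\lambda$ by Lemma 4.2(2) and (3).

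In particular, F is not a witness for (β) for any leader. If we enlarge J by vertices of F, all the witnesses therefore remain sides.

Suppose first that F meets C(λ), and put J′ = J ∪ (F ∩ C(λ)). This set has the same leaders as J, by Lemma 4.2(3). Each of its co-connected subsets lies in λ or in C(λ). The components of F ∖ J′ are tight, by the tightness of F in the first case and by Lemma 2.2 with W = λ in the second. So J′ is admissible, contradicting maximality.

Hence F misses C(λ). Every vertex of J ∖ λ is complete to λ, so Lemma 4.4 gives N(F) = J. Apply Lemma 4.5 to (F,K′) to obtain a set J′. Its arms are tight, and its leaders are the same for K and K′.

A leader of J′ not contained in J satisfies (α) or (β), by Lemma 4.5(3) and Lemma 4.2(2). Any other leader of J′ is a leader of J. If it satisfied (α), it still does. If it satisfied (β), it still does, because the neighbourhood of its witness lies in J and $\lambda_K(J')\not\subseteq J$. So J′ is admissible, again a contradiction.

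*Step 2: two sides fit together.*

Among the sides whose neighbourhood does not contain λ, choose $(E_1,K_1)$ so that $U_1=N(E_1)$ contains as many leaders of J as possible. Choose a leader $Y\not\subseteq U_1$. By Step 1 there is a side $(E_2,K_2)$ such that $U_2=N(E_2)$ contains Y but does not contain λ. By the choice of $U_1$, some leader X is contained in $U_1$ but not in $U_2$. Thus

$$X\subseteq U_1,\quad X\not\subseteq U_2,\qquad Y\subseteq U_2,\quad Y\not\subseteq U_1.$$

Only these symmetric properties are used from now on. Since $E_1\neq E_2$, we may assume that $E_2$ is an arm.

Put $P_i=\lambda_{K_i}(U_i)$. By Lemma 4.2(1) and (2), each $P_i$ meets both X and Y. As X is a co-component of $U_1$, we have $X\subseteq P_1$. Likewise $Y\subseteq P_2$. Both X and Y are co-components of $U_1\cup U_2$ and of $P_1\cup P_2$.

The set $X\cap P_2$ is a nonempty proper subset of the co-connected set X. So there are nonadjacent vertices $x\in X\setminus P_2$ and $x'\in X\cap P_2$. Since $P_2$ is a union of co-components of $U_2$, we have $x\notin U_2$, and hence $x\notin N[E_2]$. Similarly, there are nonadjacent vertices $y\in Y\setminus U_1$ and $y'\in Y\cap P_1$.

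Suppose that $E_1$ is also an arm. Then no edge joins $E_1$ to $E_2$, and $y\notin N[E_1]$. Both pockets are good. Reverse a half-chain for $(E_1,K_1)$ and follow it by a half-chain for $(E_2,K_2)$. At the junction

$$(E_1,\ P_1,\ V\setminus N[E_1]),\qquad(V\setminus N[E_2],\ P_2,\ E_2)$$

we have just verified (C1), (C2) and (N2). The result is a normal chain, contrary to our assumption.

So $(E_1,K_1)=(D,K)$. In particular D ≠ V, and y ∈ J ∖ N(D) ⊆ D. Placing $(V\setminus N[D],P_1,D)$ in front of a half-chain for $(E_2,K_2)$ gives a half-chain for (D,K). ∎

**Lemma 4.7.** *Every pocket (D,K) is good.*

*Proof.* Use induction on |D|, for all conjugates of H at once. If a vertex of D is complete to $\lambda_K(N(D))$, there is a half-chain with k = 0.

Otherwise apply Lemma 4.5 with F = D. The resulting set J′ is admissible. Indeed, its leaders not contained in N(D) are covered by Lemma 4.5(3). The others satisfy (β) with the side (D,K), by Lemma 4.5(2). Now apply Lemma 4.6. ∎

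### 4.4 Proof of Proposition 4.1

We construct an admissible set for D = V. This contradicts Lemmas 4.6 and 4.7.

Choose the irreducible subgroup H, and a set $V_0$ with $H\le A(V_0)$, so that $|V_0|$ is minimal. The projection to a leader of $V_0$ is injective on H and preserves clique elements, so its image is irreducible. Hence $V_0$ is co-connected. Also $|V_0|\ge2$, since H is noncyclic. Applying the retraction onto $A(V_0)$ gives two further facts:

- every set that is active for a conjugate of H meets $V_0$;
- if A(S) contains a conjugate of H, then $V_0\subseteq S$.

Fix $a\in V_0$. Neither V − a nor N[{a}] contains $V_0$, so H fixes no vertex of $\mathcal T_{\{a\}}$. By irreducibility some edge stabilizer in H is nontrivial. That is, C({a}) is active for some conjugate of H.

Choose a maximal co-connected set Z containing a such that W = C(Z) is active for some conjugate K. Put $J_0=Z\cup W$. A vertex z outside $J_0$ is not complete to Z, so Z ∪ {z} is co-connected. Maximality therefore gives:

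**(‡)** No vertex outside $J_0$ is complete to a subset of W that is active for some conjugate of H.

Every co-connected subset of $J_0$ lies in Z or in W, and no vertex outside $J_0$ is complete to W or to Z. By Lemma 2.2, all components of $V\setminus J_0$ are tight.

The co-connected set $V_0$ meets both Z and W, so it is not contained in $J_0$. Hence K is not contained in $A(J_0)$. By Lemma 4.3(1), after replacing K by a $J_0$-conjugate, some component F of $V\setminus J_0$ contains a K-visible vertex. The set W remains active. By Lemmas 4.3(2) and 4.7, (F,K) is a good pocket.

Since F is tight and misses C(Z), some vertex of Z lies outside N[F]. Suppose that N(F) ∩ W is active. Then $\lambda_K(N(F))\subseteq W$ by Lemma 4.2(1). Lemma 4.4 now gives a vertex of F complete to $\lambda_K(N(F))$, contrary to (‡). So N(F) ∩ W is not active.

Put J = Z ∪ N(F). We have just shown that Z is a leader of J. It satisfies (α). Every other leader lies in N(F), and so satisfies (β) with the side (F,K).

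It remains to check that the arms of J are tight. Let G be a connected subset of an arm, and let X ⊆ J ∩ N(G) be co-connected. There are three cases.

- If G misses W, it lies in a component of $V\setminus J_0$, and that component is tight.
- If G meets W and X ⊆ Z, any vertex of G ∩ W is complete to X.
- If G meets W and X ⊆ N(F) ∩ W, take e ∈ F complete to X. The set G lies in an arm other than F, so e has no neighbour in G. Apply Lemma 2.2 with {e} in place of W.

In each case G has a vertex complete to X. Thus J is admissible, and the proof is complete. ∎

## 5. Proofs of the main results

### Theorem A

Clearly (a) implies (b) and (c).

Each of (b) and (c) provides an irreducible subgroup. For (b), take a noncyclic freely indecomposable factor in the Grushko decomposition. For (c), use the standard fact that the fundamental group of such a surface is freely indecomposable relative to its boundary subgroups. Proposition 4.1 and Lemma 2.1 then give (d).

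Finally, (d) implies (a) by [SDS] for holes, by [K1] for antiholes, and by Proposition 3.3 for chains. ∎

The remaining proofs use the following observation.

**Lemma 5.1.** *In a chain, each co-component of $T_j$ has a complete vertex in $\{l,x_1,\dots,x_j\}\subseteq L_j$, and another in $\{y_{j+1},\dots,y_m,r\}\subseteq R_j$.*

*Proof.* By symmetry it suffices to prove the first assertion. For j = 0 use l. For j > 0, a co-component of $T_j$ is either complete to $x_j$ or contained in $X_j$. The set $X_j$ is a co-component of $T_{j-1}$, so induction applies. ∎

### Theorem B

First test for a fan. For each nonadjacent pair p, p′, put W = C({p,p′}). A fan with ends p and p′ exists exactly when some path joins them with interior outside W ∪ C(W). This is a connectivity test. If there is a fan, the conditions of Theorem A hold.

Suppose there is no fan. By Propositions 3.3 and 4.1, a chain implies the conditions of Theorem A, and those conditions imply that there is a normal chain. No chain has length one, because $x'_1,x_1,r,l,y_1,y'_1$ would satisfy (∗). We show that a normal chain of length m ≥ 2 can be modified so that its triples come from a list of polynomial size.

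Let 0 < j < m. By (N2), we may replace $T_j$ by $S_j$. Suppose that $D_j=R_j$ in (N1). Lemma 5.1 gives $v\in L_{j-1}$ complete to $X_j$, and $x_j$ is complete to $S_j\setminus X_j$. Hence $D_j$ is a component of $V\setminus N[\{v,x_j\}]$. The case $D_j=L_j$ is symmetric. So there are $O(|V|^3)$ candidates for the interior triples.

Next replace the first triple by

$$\big(\{l\},\ X\cup\{y'_1\},\ R_1\cup\{y_1\}\big),$$

where X is the co-component of $x_1$ in $S_1\cup\{x_1\}$. Since $x'_1\in X\subseteq X_1$, the result is still a chain. The new triple is determined by the next triple and four vertices. Modify the last triple symmetrically.

Now list all the candidates that consist of disjoint sets with no edge from L to R. Draw an arrow between two candidates if, as consecutive triples, they satisfy (C1) and (C2). Search for a directed path of positive length whose ends satisfy (C3). All of this takes polynomial time. ∎

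### Corollary C

(1) A word-hyperbolic group is finitely generated and contains no ℤ². Apply the equivalence of (a) and (b).

(2) Kim [K2, Theorem 3.12] proved that the class of graphs for which (c) fails is closed under amalgamation over cliques. By Theorem A this class is 𝒩.

(3) Since A(Γ − b) ≤ A(Γ), it suffices to show that (d) passes from Γ to Γ − b. Exchanging a and b is an automorphism of Γ. A hole or antihole contains at most one of them, so we need only consider a chain.

Delete from the sets $L_j$ and $R_j$ all vertices outside $\{l,r\}\cup\bigcup_i T_i$. The vertex $x_1$ is adjacent to l but not to r, so {a,b} ≠ {l,r}. Thus if {a,b} meets no $T_i$, the chain uses at most one of a and b, and we are done.

Suppose that {a,b} meets $T_i$. By Lemma 5.1 and (C1), whenever {a,b} meets $T_j$ it misses $L_j\cup R_j$. In particular it misses $L_j$ for j ≤ i, and it misses $R_j$ for j ≥ i. So it meets at most one set of each triple.

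Replace b by a throughout. The triples remain disjoint, (C1) and (C3) are preserved, and no pair $\{x_j,x'_j\}$ or $\{y_j,y'_j\}$ is collapsed. In a set containing both a and b, any co-component with at least two vertices contains both or neither, and it stays co-connected when b is deleted. So (C2) is also preserved, and Γ − b has a chain. ∎

### Theorem D

Put m = n − 5. Start with an induced path $T_0$ on three vertices, and a vertex l joined to all three. For j = 1, …, m, do the following.

1. Name the two ends of $T_{j-1}$ as $x_j$ and $x'_j$, in either order, and name its middle vertex $y'_j$.
2. Add a new vertex $y_j$ joined exactly to $x_j$ and $x'_j$.
3. Let $T_j$ be the path $y'_j,x'_j,y_j$.

Finally add a vertex r joined to the three vertices of $T_m$. Call the resulting graph Λ. It has n vertices, and the construction can also be run backwards from r.

The sets $T_j$ form a chain together with $L_j=\{l,x_1,\dots,x_j\}$ and $R_j=\{y_{j+1},\dots,y_m,r\}$. So Λ ∉ 𝒩.

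*No holes or antiholes.* At each stage, one end of the current path has all its neighbours adjacent to the other end. So no induced path of length at least three joins the two ends, and adding the next vertex creates no hole.

Order the vertices as l, $y'_1$, $x_1$, $x'_1$, $y_1,\dots,y_m$, r. Each vertex other than r has at most two earlier neighbours. Hence every induced subgraph of minimum degree at least three contains r. The neighbourhood of r is a three-vertex path, which does not occur as a neighbourhood in an antihole of length at least six.

*Minimality.* In any chain, each vertex of $T_j$ has a neighbour in $T_j$. It has two further neighbours by Lemma 5.1. Also $|T_0|,|T_m|\ge3$. So the sets $T_j$ and the two vertices of (C3) induce a subgraph of minimum degree at least three. Therefore Λ − r has no chain and lies in 𝒩. By symmetry, so does Λ − l.

Any other vertex v is an end of some path $T_j$. Then Λ − v is an amalgam, over the edge $T_j-v$, of induced subgraphs of Λ − r and Λ − l. It lies in 𝒩 by Corollary C(2).

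*Counting.* For each 2 ≤ j ≤ m we choose whether $x_j=y_{j-1}$. This gives $2^{m-1}$ sequences of choices. The pair (Λ,r) determines the sequence. Indeed, $T_m=N(\{r\})$. In the graph built after j ≥ 1 steps, $y_j$ is the only end of $T_j$ of degree two, because $y'_j$ also has a neighbour in $L_{j-1}$. So we can recover $T_{j-1}$ and continue backwards.

Moreover, l and r are the only vertices whose neighbourhood is a three-vertex path. The graph Λ − {l,r} is bipartite, and each of its vertices lies on a four-cycle in it. So if another vertex had such a neighbourhood, the middle of that path would be l or r. The vertex would then be the middle of $T_0$ or of $T_m$, and these have degree at least four by Lemma 5.1.

Each isomorphism class therefore arises from at most two sequences. There are at least $2^{m-2}=2^{n-7}$ classes. ∎
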